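\documentclass[10pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\LL}{\mathbb L}
\newcommand{\PP}{\mathbb P}
\newcommand{\gm}{\mathfrak m}
\newcommand{\ga}{\mathfrak a}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title{Arnold diffusion for almost every orbit in infinite lattices\\ with one chaotic impurity}
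\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study an infinite lattice of penduli or rotators with nearest neighbor coupling, in any dimension. One site is weakly coupled to a Hamiltonian impurity with two degrees of freedom, a geodesic flow on a hyperbolic surface. We prove that the whole system has the Kolmogorov property in every pure thermal phase, at every temperature, however weak the coupling between the sites. In particular, almost every orbit transfers energy along every path of the lattice. For weakly coupled rotators, which are a priori stable, the impurity can be created by a smooth small perturbation on finitely many sites. This gives Arnold diffusion at all the other sites on a set of positive Gibbs measure.

The proof is a Hopf argument with an infinite dimensional center. Its main steps are a trace theorem, which restricts measurable functions to sets of measure zero, and the analysis of scattering maps along grazing orbits.
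\end{abstract}

\tableofcontents

\section{Introduction}

Fermi, Pasta and Ulam \cite{FPU} asked whether a weak nonlinear coupling makes a lattice of oscillators share its energy and reach thermal equilibrium. Perturbation theory shows how much stands in the way. There are invariant tori on which the energy stays localized forever \cite{FSW}, and at positive temperature transport can be slower than any power of the coupling \cite{DRH1}.

In the other direction, Arnold diffusion \cite{Arnold} provides orbits along which the energy does move. Kaloshin, Levi and Saprykina \cite{KLS} and Huang \cite{Huang} found such orbits in periodic lattices of penduli. Giuliani and Guardia \cite{GG} constructed them in infinite lattices, along arbitrary paths. These theorems concern exceptional orbits of specially chosen couplings. Physical couplings and a priori stable lattices are singled out as open problems in \cite{GG}. Behind both lies the original question, which is about \emph{typical} orbits.

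This paper answers that question for the usual lattices once a single defect is allowed. We consider the formal Hamiltonian
\begin{equation}\label{HL}
H_{\LL}=\sum_{j\in\LL}E_j+\eps\sum_{j\sim k}W(q_j-q_k),\qquad E_j=\frac{p_j^2}{2}+V(q_j),\qquad (p_j,q_j)\in\R\times\T ,
\end{equation}
where $\LL=\Z^m$ and the second sum runs over the edges. The main examples have $W=1-\cos$, with $V=\cos q-1$ (penduli) or $V=0$ (rotators).

The defect is a particle moving at speed $\lambda$ on a closed oriented surface $\Sigma$ of curvature $-1$. It feels the site $0$ only while it crosses a small disc $D\subset\Sigma$. If $(\mathbf q,\xi)\in T^*\Sigma$ is its state and $\rho=|\xi|>0$, the full Hamiltonian is
\begin{equation}\label{H}
H=H_{\LL}+\lambda\rho+\mu G,\qquad G=\chi(\rho)\,g(\mathbf q)\cos q_0 .
\end{equation}
Here $g\ge0$ is smooth, $\{g>0\}=D$, and for now $\chi(\rho)=\rho/(1+\rho)$. The system is autonomous, and it has no noise and no friction.

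Each Gibbs measure $\gm$ of $H_\LL$ at inverse temperature $\beta$ gives an invariant probability measure for \eqref{H},
\begin{equation}\label{P}
d\PP=Z^{-1}e^{-\beta(\lambda\rho+\mu G)}\,d\mathbf q\,d\xi\,d\gm .
\end{equation}
We call $\PP$ a \emph{pure phase} if $\gm$ is extremal. When $m=1$, or when $\beta|\eps|$ is small, there is only one Gibbs measure.

\subsection{Main results}

The disc has to be \emph{admissible} (Definition \ref{def:adm}). Every $\Sigma$ contains admissible discs of every sufficiently small radius. We say that a measure preserving flow has the \emph{Kolmogorov property} if its time one map is a $K$-automorphism. Such a flow is ergodic and mixing, and has positive entropy.

\begin{theorem}\label{thm:K}
Fix $m\ge1$, $V\in C^\infty(\T)$, an even non-constant real analytic function $W$ on $\T$, and $\eps_*>0$. Let $D$ be admissible, let $g$ be as above and let
\[
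\lambda>\big(\|V''\|_\infty+4m\eps_*\|W''\|_\infty\big)^{1/2}.
\]
There is $\mu_0>0$ such that, for all $0<|\mu|<\mu_0$, all $0<|\eps|\le\eps_*$ and all $\beta>0$, the flow of \eqref{H} has the Kolmogorov property with respect to every pure phase.
\end{theorem}

\begin{corollary}\label{cor}
In Theorem \ref{thm:K} take $V=\cos q-1$ or $V=0$. Then $\PP$-almost every orbit has the following properties.
\begin{enumerate}
\item[(a)] For every site $j$, the distribution of $p_j(t)$, $0\le t\le T$, tends to the centered Gaussian of variance $1/\beta$ as $T\to\infty$. In particular $\limsup_{t\to\infty}E_j(t)=\infty$.
\item[(b)] For every path $\{\sigma_i\}_{i\ge0}$ in the lattice, all $h,\eta>0$ and all radii $R_i$, there are times $t_i\uparrow\infty$ such that
\[
|E_{\sigma_i}(t_i)-h|<\eta,\qquad |E_k(t_i)|<\eta\quad\text{for }0<|k-\sigma_i|\le R_i .
\]
\end{enumerate}
Moreover, every probability measure which is absolutely continuous with respect to $\PP$ converges to $\PP$ under the flow.
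\end{corollary}

The Hamiltonian \eqref{H} is not nearly integrable, because of the impurity. The second theorem is about a nearly integrable, a priori stable system made only of rotators. Let $B=\{e_1,2e_1,3e_1,4e_1\}\subset\Z^m$.

\begin{theorem}\label{thm:rot}
Let $m$ and $W$ be as in Theorem \ref{thm:K}, and fix $r\in\mathbb N$ and $\eta_0>0$. There are $\eps_0>0$ and $C^\infty$ functions $P_0,P_1$ of finitely many sites, bounded with all their derivatives and with $\|P_0\|_{C^r}<\eta_0$, such that the following holds. For $0<|\eps|<\eps_0$, the flow of
\begin{equation}\label{Hrot}
\sum_{j\in\Z^m}\frac{p_j^2}{2}+\eps\sum_{j\sim k}W(q_j-q_k)+P_0+\eps P_1
\end{equation}
leaves invariant a non-empty open set $\Omega$, which is independent of $\eps$ and is defined by conditions on the four sites of $B$. For every Gibbs measure of \eqref{Hrot}, the set $\Omega$ has positive measure, and almost every orbit in $\Omega$ satisfies (a) and (b) for all sites $j,\sigma_i,k$ outside $B$.
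\end{theorem}

\subsection{Comments on Theorems \ref{thm:K} and \ref{thm:rot}}

\begin{enumerate}
\item There is no threshold in $\eps$. One fixed impurity thermalizes the whole lattice for arbitrarily small $\eps\neq0$. For $\eps=0$, all the energies $E_j$, $j\neq 0$, are conserved. Large $\eps$ is allowed too.
\item We impose no invariant subspaces, no Melnikov condition and no genericity on the lattice. Moreover, $\Z^m$ can be replaced by any infinite connected graph of bounded degree (Theorem \ref{thm:tech}).
\item The impurity has finite mean energy, so it cannot impose a temperature as a reservoir would. The temperature is that of the lattice.
\item We do not prove ergodicity of \eqref{HL} without a defect. The proof uses that the impurity is faster than the lattice and that $g$ vanishes outside a disc. It gives no rate of mixing. It needs bounded second derivatives of the potentials, which excludes the polynomial Fermi--Pasta--Ulam chain.
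\end{enumerate}

\subsection{Comparison with earlier results}

Property (b) is the counterpart of the main result of \cite{GG} for almost every orbit. In \cite{GG} all the other sites have small energy. Here a finite radius is unavoidable, since a thermal configuration has sites of arbitrarily large energy at any given time.

There has been much recent progress on the existence of unstable orbits. See the preprints \cite{Gulkanov}, for generic analytic systems in finite dimension, and \cite{Chen}, for the cubic Schr\"odinger equation. Those results do not concern the measure of the unstable orbits. Sets of diffusing orbits of positive measure are known in finite dimensional Gevrey examples \cite{MS}.

The classical ergodic infinite Hamiltonian systems, such as hard rods \cite{Sinai} and harmonic crystals \cite{LL}, are solvable. For anharmonic lattices one usually adds noise at every site \cite{FFL}, or takes every site to be chaotic \cite{BLPS,DL}. Jak\v si\'c and Pillet \cite{JP} showed that an infinite linear reservoir brings a finite nonlinear system to equilibrium. In Theorem \ref{thm:K} the roles are exchanged, and it is the infinite nonlinear system that is brought to equilibrium. The statement is a classical analogue of the avalanche scenario of \cite{DRH2}, in which a small ergodic region destroys localization around it.

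In finite dimension, the closest result is that of Shub and Wilkinson \cite{SW} on ergodic perturbations of the product of an Anosov map and a symplectic map. Such results rest on the theorem that accessibility implies the Kolmogorov property for center bunched partially hyperbolic systems \cite{BW}. Its proof uses density points and Vitali coverings. These tools are not available in our phase space, and neither is the notion of an open accessibility class. Ergodicity of all finite truncations would not be enough, since it carries no uniform time scale.

\subsection{Main tools and heuristics of the mechanism}

Suppose the impurity grazes $D$ once, and never meets it before or after. Its only effect is a small instantaneous kick to $p_0$, paid for by $\rho$. Such kicks, combined with the lattice dynamics, generate every local change of the configuration. However, these orbits have measure zero, so a measurable invariant set has no obvious reason to notice them. The proof shows that it must. It has four steps.

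\begin{enumerate}
\item The impurity gives the full system one dimensional strong stable and unstable manifolds. We prove that sliding along them distorts $\PP$ by a bounded factor, following \cite{BP,PS}.
\item A measurable function which is constant along these manifolds has a trace on each hypersurface of orbits whose past, or future, misses $D$. The traces are related by scattering maps in the sense of \cite{DLS}. This replaces the continuity theorem of \cite{ASV}. We use only $L^1$ estimates in thin slabs.
\item Grazing orbits give scattering maps which tend to the identity, and whose generator is exactly the kick. The use of orbits which avoid the support of a perturbation is familiar from the theory of accessibility \cite{DW}.
\item Lie brackets carry the invariance from site $0$ to all sites, as in finite networks with heat baths \cite{EPR,CE}. Zero--one laws then show that the trace is constant.
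\end{enumerate}

For Theorem \ref{thm:rot} we plant the impurity in an island of periodic motion. Such islands are used to create positive entropy in \cite{BI,BCI}.

\subsection{Structure of the paper}

Section \ref{sec:setting} fixes the setting. Section \ref{sec:detailed} states a more general theorem, reduces it to four propositions, and deduces the results above. The propositions are proved in Sections \ref{sec:manifolds}--\ref{sec:brackets}. Admissible discs are constructed in Appendix \ref{app}.

\section{Functional setting}\label{sec:setting}

From now on we assume the following.
\begin{itemize}
\item[\textbf{H1}] $\LL$ is an infinite connected graph with degrees at most $\bar d$ and a marked vertex $0$. The potential $V$ is smooth, $W$ is even, analytic and non-constant, $\eps\ne0$, and
\[
\|V''\|_\infty+2\bar d\,|\eps|\,\|W''\|_\infty\le\omega^2,\qquad 0<\omega<\lambda .
\]
\item[\textbf{H2}] $\chi\ge0$ is smooth on $(0,\infty)$, the set $J=\{\chi>0\}$ is a non-empty interval, and $|(\rho\partial_\rho)^k\chi|\le C\min\{1,\rho\}$ for $0\le k\le3$.
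\end{itemize}
Since $\dot\rho$ is proportional to $\chi(\rho)$, the condition $\rho\in J$ is invariant. We restrict the flow and the measure \eqref{P} to it.

\subsection{The flow and the Gibbs measures}

Identify the unit cotangent bundle of $\Sigma$ with $M=\Gamma\backslash PSL_2(\R)$. Let $\mathsf R,\mathsf U,\mathsf S$ be the vector fields which generate right multiplication by
\[
a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad
u_t=\begin{pmatrix}1&0\\t&1\end{pmatrix},\qquad
s_t=\begin{pmatrix}1&t\\0&1\end{pmatrix}.
\]
These are the geodesic flow and the unstable and stable horocycle flows. They preserve the Haar measure $d\theta$, and the Liouville measure is $\rho\,d\rho\,d\theta$. The phase space is
\[
X=M\times\cZ,\qquad \cZ=J\times(\R\times\T)^{\LL},\qquad z=(\theta,\zeta),\quad \zeta=(\rho,p,q),
\]
with the product topology. A tangent vector whose $M$-component is $v_u\mathsf U+v_s\mathsf S+v_r\mathsf R$ has norm
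\[
|v|=\max\Big\{|v_u|,\,|v_s|,\,|v_r|,\,|\delta\rho|/\rho,\ \sup_j|\delta q_j|,\ \omega^{-1}\sup_j|\delta p_j|\Big\}.
\]
We write $\dist$ for the associated distance, which may be infinite. Continuity refers to the product topology. Uniform continuity and uniform convergence refer to $\dist$.

For finite $\Lambda\ni0$, let $H_\Lambda$ be the sum of the terms of $H_\LL$ which involve $\Lambda$. A probability measure $\gm$ is a Gibbs measure if, for all such $\Lambda$, its conditional law given the sites outside $\Lambda$ is proportional to $e^{-\beta H_\Lambda}dp_\Lambda\,dq_\Lambda$. The momenta are then independent Gaussians, independent of $q$, and the finite dimensional marginals have positive bounded densities. Extremal Gibbs measures have a trivial tail $\sigma$-algebra, and every Gibbs measure is a mixture of extremal ones \cite[Chapter 7]{Georgii}. On $\cZ$ we use the finite measure
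\[
d\nu=e^{-\beta\lambda\rho}\,d\rho\,d\gm .
\]

The \emph{truncated flow} $\phi^\Lambda_t$ freezes the sites outside $\Lambda$ and moves the other variables by the Hamiltonian $H_\Lambda+\lambda\rho+\mu G$. It preserves $\PP$, by Liouville's theorem.

\begin{lemma}\label{lem:flow}
The equations of \eqref{H} define a continuous flow $\phi_t$ on $X$ which preserves $\PP$. If $\Lambda_n\uparrow\LL$, $z_n\to z$ and $t_n\to t$, then $\phi^{\Lambda_n}_{t_n}z_n\to\phi_tz$. The same convergence holds for solutions of the variational equations with a fixed bounded initial vector.
\end{lemma}

\begin{proof}
The forces are bounded. So every solution, truncated or not, satisfies $|p_j(t)-p_j|\le C|t|$ and $|q_j(t)-q_j-tp_j|\le Ct^2$ at each moving site, while $\theta$ and $\log\rho$ have bounded speed. By the Arzel\`a--Ascoli theorem, truncated solutions have limit points, and these solve the full equations. Two solutions with the same initial condition stay at finite distance, so they coincide by Gronwall's inequality. This gives existence, uniqueness, convergence and continuity. The same argument applies to bounded solutions of the variational equations. Invariance of $\PP$ passes to the limit on bounded continuous functions.
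\end{proof}

In the same way $H_\LL$ defines a flow $\phi^0_t$ on $\cZ$ which fixes $\rho$ and preserves $\nu$. By \textbf{H1},
\begin{equation}\label{lip}
\dist(\phi^0_t\zeta,\phi^0_t\zeta')\le e^{\omega|t|}\dist(\zeta,\zeta').
\end{equation}
All differential computations below are made for truncated flows, with constants independent of $\Lambda$. Their integrated forms pass to the limit by Lemma \ref{lem:flow}.

\subsection{Coordinates adapted to a geodesic}

We lift the flow, the measure and all functions to $PSL_2(\R)\times\cZ$ without changing notation. The chart centered at $\theta_*\in PSL_2(\R)$ is defined as follows. For $\theta=\theta_*\cdot(\theta_{ij})$ with $\theta_{11},\theta_{22}>0$, set
\[
x=\frac{\theta_{21}}{\theta_{11}},\qquad y=\frac{\theta_{12}}{\theta_{22}},\qquad \tau^+=2\log\theta_{11},\qquad \tau^-=-2\log\theta_{22}.
\]
Both $(x,y,\tau^+)$ and $(x,y,\tau^-)$ are coordinate systems, and
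\begin{equation}\label{Delta}
\tau^+-\tau^-=\Delta(x,y):=-2\log(1-xy).
\end{equation}
The field $\mathsf R$ preserves $x,y$ and increases $\tau^\pm$ at unit speed. The field $\mathsf U$ preserves $y,\tau^-$, and $\mathsf S$ preserves $x,\tau^+$. Also $dx(v)=\theta_{11}^{-2}v_u$.

View $\theta_*$ as the upward unit vector at the point $i$ of the upper half plane. Then $(x,y)$ labels the geodesic $\gamma_{x,y}$ from $y$ to $1/x$, and $\gamma_{0,0}$ is the imaginary axis.

Fix an open disc $D\subset\Sigma$, a chart, and $\delta_0\in(0,1/100)$. A number $x_0$ with $|x_0|<\delta_0/4$ is a \emph{free future} if all points with $x=x_0$, $|y|\le2\delta_0$, $\tau^+\ge1/2$ project to $\Sigma$ at distance at least $\delta_0$ from $D$. A number $y_0$ with $|y_0|<\delta_0/4$ is a \emph{free past} if the same holds for $y=y_0$, $|x|\le2\delta_0$, $\tau^-\le-1/2$.

\begin{definition}\label{def:adm}
An embedded open geodesic disc $D$ of radius less than $1/100$ is \emph{admissible} if, for some chart and some $\delta_0$, the following hold.
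\begin{enumerate}
\item[(i)] A lift $\widetilde D$ of $D$ is tangent to the imaginary axis at $i$ and lies to its right. The base points of $\{|x|,|y|\le2\delta_0,\ |\tau^+|\le10\}$ meet no other lift of $\overline D$.
\item[(ii)] $0$ is a free future and a free past. Free futures accumulate at $0$ from both sides, and there is a negative free past.
\end{enumerate}
\end{definition}
In the region of (i), the disc $\widetilde D$ is met only where $|\tau^\pm|<1/10$.

\section{A detailed statement of the main results}\label{sec:detailed}

Our last hypothesis is the following.
\begin{itemize}
\item[\textbf{H3}] $g\in C^\infty(\Sigma)$, $g\ge0$, and $\{g>0\}$ is an admissible disc $D$.
\end{itemize}

\begin{theorem}\label{thm:tech}
Assume \textbf{H1}--\textbf{H3}. There is $\mu_0>0$, depending only on $V,W,\bar d,\omega,\lambda,\chi,\Sigma,g$, such that for $0<|\mu|<\mu_0$ the flow $\phi_t$ has the Kolmogorov property with respect to every pure phase, for every $\beta>0$.
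\end{theorem}

Theorem \ref{thm:K} is a special case. Below, $\mu\neq0$ is always small. The constants $C$ in estimates of measures may depend on $\beta$, but the smallness of $\mu$ does not.

\subsection{Description of the proof of Theorem \ref{thm:tech}}

\begin{definition}
A bounded measurable function $\Phi$ on $X$ is \emph{saturated} if there is a set $X'$ of full measure such that $\Phi(z)=\Phi(z')$ whenever $z,z'\in X'$ and $\dist(\phi_tz,\phi_tz')$ tends to zero exponentially, either as $t\to+\infty$ or as $t\to-\infty$.
\end{definition}

If $\Phi$ is saturated, so is $\Phi\circ\phi_t$. We shall prove that saturated functions are constant.

\subsubsection{Invariant manifolds}

In any chart, let $\cQ=\{|x|,|y|<1/10,\ |\tau^+|<5\}\times\cZ$.

\begin{proposition}\label{prop:man}
There is $\lambda_1>\omega$ such that every chart carries a local flow $U_b(z)$, defined and continuous for $z\in\cQ$ and $|b|\le1/10$, with the following properties.
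\begin{enumerate}
\item[(i)] $x(U_bz)=x(z)+b$, while $y$, $\tau^-$ and $\zeta$ change by $O(|\mu|^{1/2}|b|)$.
\item[(ii)] $\dist(\phi_{-t}z,\phi_{-t}U_bz)\le C|b|e^{-\lambda_1t}$ for $t\ge0$.
\item[(iii)] $\PP(\cQ\cap U_b^{-1}A)\le C\,\PP(A)$ for all Borel sets $A$.
\end{enumerate}
There is also a local flow $S_b$ with the same properties, with $(x,y,\tau^-,\phi_{-t})$ replaced by $(y,x,\tau^+,\phi_t)$.
\end{proposition}

By (ii) and (iii), a saturated function satisfies $\Phi\circ U_b=\Phi=\Phi\circ S_b$ almost everywhere in $\cQ$, for each $b$.

\subsubsection{Scattering maps and traces}

We now use the chart of Definition \ref{def:adm}. Put $T=5/(2\lambda)$ and $\cW_a=(-a,a)\times\cZ$, with points $w=(\tau,\zeta)$ and measure $d\tau\,d\nu$. Incoming and outgoing states are labelled by
\[
\pi^-z=\big(\tau^-+\tfrac52,\ \phi^0_T\zeta\big),\qquad \pi^+z=\big(\tau^+-\tfrac52,\ \phi^0_{-T}\zeta\big).
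\]

\begin{lemma}\label{lem:S}
Let $|x_0|,|y_0|<\delta_0/4$ and $w\in\cW_1$. There is a unique $z$ with
\[
|x(z)|<\delta_0,\qquad y(z)=y_0,\qquad \pi^-z=w,\qquad x(\phi_{2T}z)=x_0 ,
\]
and it is a Lipschitz function of $(x_0,y_0,w)$. The \emph{scattering map} $\cS_{x_0,y_0}w=\pi^+\phi_{2T}z$ is uniformly $O(\mu)$-close to the shift $(\tau,\zeta)\mapsto(\tau+\Delta(x_0,y_0),\zeta)$. It equals this shift if $\gamma_{x_0,y_0}$ misses $\widetilde D$. The image under $\cS_{x_0,y_0}$ of the measure $d\tau\,d\nu$ on $\cW_1$ is at most $d\tau\,d\nu$, with equality on $\cW_{1/2}$.
\end{lemma}

\begin{proof}
For $\mu=0$ the map $\phi_{2T}$ preserves $x,y$ and adds $5$ to $\tau^\pm$. For small $\mu$ it is uniformly $O(\mu)$-close to that map in $C^1$. So at fixed $(y,\tau^-,\zeta)$,
\begin{equation}\label{mono}
\tfrac12\le\partial_x(x\circ\phi_{2T})\le2 .
\end{equation}
Together with \eqref{Delta}, this proves everything except the last statement.

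For that statement, consider the truncated system. The contact form of the geodesic flow equals $d\tau^-$ on $\{y=y_0\}$ and $d\tau^+$ on $\{x=x_0\}$. Hence, on these hypersurfaces, the symplectic form is the pullback of $d\rho\wedge d\tau+\sum_{j\in\Lambda}dp_j\wedge dq_j$ by $\pi^-$ and $\pi^+$ respectively. So the scattering map preserves this form. It also preserves $\lambda\rho+H_\Lambda$, because $g$ vanishes at $z$ and at $\phi_{2T}z$.

In the coordinates $(\tau,\log\rho,p,q)$, with $\rho\in(0,\infty)$, the map is $C^1$-close to a small translation, and it preserves the conditions $\rho\in J$ and $\rho\notin J$. Thus it is injective and its image contains $\cW_{1/2}$. This proves the statement for truncated systems. It passes to the limit on bounded continuous functions.
\end{proof}

Define the incoming and outgoing slabs
\begin{align*}
\cN^-_\delta(y_0)&=\{|x|<\delta_0,\ |y-y_0|<\delta,\ -4<\tau^-<-1\}\times\cZ,\\
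\cN^+_\delta(x_0)&=\{|y|<\delta_0,\ |x-x_0|<\delta,\ 1<\tau^+<4\}\times\cZ .
\end{align*}

\begin{proposition}\label{prop:trace}
Let $\Phi$ be saturated, $y_0$ a free past and $x_0$ a free future.
\begin{enumerate}
\item[(i)] There are unique $F^-_{y_0},F^+_{x_0}\in L^\infty(\cW_{3/2})$, the \emph{traces} of $\Phi$, such that as $\delta\to0$
\[
\frac1\delta\int_{\cN^-_\delta(y_0)}|\Phi\circ\phi_T-F^-_{y_0}\circ\pi^-|\,d\PP\to0,\qquad
\frac1\delta\int_{\cN^+_\delta(x_0)}|\Phi\circ\phi_{-T}-F^+_{x_0}\circ\pi^+|\,d\PP\to0 .
\]
\item[(ii)] $F^-_{y_0}=F^+_{x_0}\circ\cS_{x_0,y_0}$ almost everywhere on $\cW_1$.
\item[(iii)] If $F^+_0$ is constant on $\cW_{1/2}$, then $\Phi$ is constant almost everywhere.
\end{enumerate}
\end{proposition}

\subsubsection{The kick and its propagation}

Let $\cT$ be the space of test functions on $\cZ$ which depend on $\rho$ and finitely many sites, are smooth, are polynomial in $p$, and vanish for $\rho$ outside a compact subset of $J$. The energy preserving kick at the site $j$ is
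\[
\widehat\partial_{p_j}=\partial_{p_j}-\lambda^{-1}p_j\,\partial_\rho .
\]
It is antisymmetric on $\cT$ with respect to $\nu$.

\begin{proposition}\label{prop:kick}
Let $\Phi$ be saturated. On $\cW_{3/4}$ the trace $F^+_0$ is a function $F(\zeta)$ of $\zeta$ alone, and
\begin{equation}\label{kick}
\int F\,\sin q_0\ \widehat\partial_{p_0}\psi\,d\nu=0\qquad\text{for all }\psi\in\cT .
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:br}
Let $\gm$ be extremal and $F\in L^\infty(\nu)$. If $F\circ\phi^0_t$ satisfies \eqref{kick} for all $t$ in an interval $(-t_0,t_0)$, then $F$ is constant.
\end{proposition}

\subsubsection{End of the proof}

Let $\Phi$ be saturated, and let $F$ be as in Proposition \ref{prop:kick}. The flow is uncoupled in the outgoing slab. So for $|\lambda t|<1/4$, Proposition \ref{prop:trace}(i) shows that the trace of $\Phi\circ\phi_t$ on $\cW_{1/2}$ is $F\circ\phi^0_t$. Apply Proposition \ref{prop:kick} to $\Phi\circ\phi_t$. By Proposition \ref{prop:br}, $F$ is constant, and by Proposition \ref{prop:trace}(iii) so is $\Phi$.

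We now use two classical facts about an automorphism of a Lebesgue probability space \cite{Rokhlin}. First, the future and past tail $\sigma$-algebras of a finite partition coincide modulo null sets. Second, if these tails are trivial for an increasing sequence of finite partitions which generates the $\sigma$-algebra, then the automorphism is a $K$-automorphism.

Choose such a sequence of partitions $\mathcal P$ of $X$, by cutting $M$ into piecewise smooth cells and finitely many of the coordinates $\log\rho,p_j,q_j$ into intervals. The $\eta$-neighborhood of the boundary of $\mathcal P$ has measure $O(\eta)$. By the Borel--Cantelli lemma, for almost every $z$ the point $\phi_nz$ is at distance at least $n^{-2}$ from this boundary when $|n|$ is large. An orbit which is exponentially asymptotic to that of $z$ therefore eventually has the same itinerary.

A tail event of $\mathcal P$ agrees almost everywhere with an event determined by the remote future itinerary, and also with one determined by the remote past itinerary. So its indicator is saturated, and the event is trivial. This proves Theorem \ref{thm:tech}. \qed

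\subsection{Proofs of Corollary \ref{cor} and Theorem \ref{thm:rot}}

\begin{proof}[Proof of Corollary \ref{cor}]
By Birkhoff's theorem, the empirical measures of almost every orbit converge weakly to $\PP$. This gives (a). Since $\PP$ has full support, such an orbit visits every non-empty open set at arbitrarily large times. This gives (b). The last statement follows from mixing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rot}]
Number the sites of $B$ from $1$ to $4$. Let $v\in C^\infty(\T)$ equal $q^2/2$ for $|q|\le1$, and let $a>0$ be small. Near the origin,
\[
\sum_{i\in B}\Big(\frac{p_i^2}{2}+a^2v(q_i)\Big)=aN,\qquad N=I_1+\dots+I_4,
\]
where $(I_i,\varphi_i)$ are the action-angle variables of the harmonic oscillator. Put $\mathsf w_i=\sqrt{I_i}\,e^{\mathrm i(\varphi_i-\varphi_4)}$ for $i\le3$. For small $N_0$, the variables $(N,\varphi_4,\mathsf w)$ are symplectic coordinates on $\{|\mathsf w|^2<N<4N_0\}$, where $\mathbb C^3$ is identified linearly with $T^*\R^3$.

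Embed $\Sigma\times(-1,1)$ smoothly in a small ball of $\R^3$ centered at $0$, and let $(\mathsf s,\mathsf t)$ be the coordinates of $T^*(-1,1)$. For small $\rho_0$, the cotangent lift embeds $\{\rho<4\rho_0\}\times\{\mathsf s^2+\mathsf t^2<4\rho_0^2\}$ symplectically in $\{|\mathsf w|^2<N_0\}$. Set $J=(2\rho_0,3\rho_0)$ and
\[
\Omega=\{2N_0<N<3N_0,\quad \rho\in J,\quad \mathsf s^2+\mathsf t^2<\rho_0^2\}.
\]
Let $\vartheta$ be a smooth function of the sites of $B$ which equals $1$ near $\overline\Omega$ and has compact support in the part of the coordinate domain where $\rho>0$. Choose $\chi$ and $g$ as in \textbf{H2} and \textbf{H3}, and define
\[
P_0=a^2\sum_{i\in B}v(q_i)+\lambda\vartheta\rho,\qquad
P_1=\vartheta\Big(G+W(q_0-q_{5e_1})-\sum_{j\sim k,\ \{j,k\}\cap B\ne\emptyset}W(q_j-q_k)\Big).
\]
Taking first $a$ and then $\lambda$ small, we get $\|P_0\|_{C^r}<\eta_0$.

Let $\LL$ be the graph $\Z^m\setminus B$ with the additional edge $\{0,5e_1\}$. It is connected. Near $\overline\Omega$, the Hamiltonian \eqref{Hrot} equals $aN+H_\LL+\lambda\rho+\eps G$. Hence $N,\mathsf s,\mathsf t$ are constant, $\Omega$ is invariant, and $(\theta,\zeta)$ evolves by \eqref{H} with $\mu=\eps$. Take $\omega=\lambda/2$. Since $\mu_0$ does not depend on $\eps$, Theorem \ref{thm:tech} applies for all small $\eps\ne0$.

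Now restrict a Gibbs measure of \eqref{Hrot} to $\Omega$. Its conditional laws in the finite sets containing $B$ and $0$ show that $(\theta,\zeta)$ has a law of the form \eqref{P}, with $\gm$ a Gibbs measure of $H_\LL$. This law is a mixture of pure phases. The proof of Corollary \ref{cor} applies to each of them.
\end{proof}

\section{Strong invariant manifolds and their absolute continuity}\label{sec:manifolds}

We prove Proposition \ref{prop:man} for $U_b$. The proof for $S_b$ is the same with time reversed. In the first three steps $\phi_t$ is a truncated flow, with the frozen sites fixed.

\medskip\noindent\textbf{Step 1: cones.}
Write $v=(v_u,v')$, where $v'$ collects all components other than $v_u$. The variational equation has the form
\[
\dot v=\begin{pmatrix}\lambda&0\\0&A(q)\end{pmatrix}v+\mu K(z)v .
\]
By \textbf{H1} and \textbf{H2}, the operators $A$ and $K$ are bounded and Lipschitz, and $A$ increases norms at rate at most $\omega$. The slope $\varsigma=v'/v_u$ satisfies
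\begin{equation}\label{ric}
\dot\varsigma=(A(q)-\lambda)\varsigma+\mu K_1(z,\varsigma),\qquad \frac{d}{dt}\log|v_u|=\lambda+\mu K_2(z,\varsigma),
\end{equation}
with $K_1,K_2$ bounded and Lipschitz for $|\varsigma|\le1$.

Let $\mathcal C=\{|v'|\le|\mu|^{1/2}|v_u|\}$ and fix $\omega<\omega_1<\lambda_1<\lambda$. For small $\mu$, the cone $\mathcal C$ is forward invariant, and its vectors grow at rate at least $\lambda_1$. Outside $\mathcal C$ we have $|\mu||v|\le|\mu|^{1/2}|v'|$, so there $|v'|$ grows at rate at most $\omega_1$.

\medskip\noindent\textbf{Step 2: approximate flows.}
The field $e^{\beta\mu G}\mathsf U$ preserves $\PP$. So does its image $Z^t$ under $\phi_t$, $t\ge0$, and $Z^t$ lies in $\mathcal C$. Put $\mathcal J=dx(Z^t)>0$ and let $U^t_b$ be the flow of $Z^t/\mathcal J$. For $z\in\cQ$ and $|b|\le1/10$, the cone condition keeps $U^t_bz$ inside $\cQ'=\{|x|,|y|<1/4,\ |\tau^+|<6\}\times\cZ$ and gives (i). Step 1 also gives
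\begin{equation}\label{back}
\dist(\phi_{-s}z,\phi_{-s}U^t_bz)\le C|b|e^{-\lambda_1s},\qquad 0\le s\le t .
\end{equation}

Let $\varsigma_1,\varsigma_2$ solve \eqref{ric} on $[-t,0]$ along the orbits of $z$ and $U^t_bz$, with both starting from $0$. The difference $|\varsigma_1-\varsigma_2|$ is damped at rate at least $(\lambda-\omega)/2$ and is forced by a constant times the distance in \eqref{back}. Its integral over $[-t,0]$ is therefore bounded. The second equation in \eqref{ric} then gives
\[
C^{-1}\le\mathcal J(U^t_bz)/\mathcal J(z)\le C .
\]
Since $U^t_b$ preserves the measure $\mathcal J\,\PP$, this proves (iii) for $U^t_b$, uniformly in $t$ and $\Lambda$.

\medskip\noindent\textbf{Step 3: dependence on $t$.}
By construction,
\begin{equation}\label{Ut}
\phi_{-t}U^t_bz=(\phi_{-t}z)\,u_{\sigma(t)},\qquad |\sigma(t)|\le Ce^{-\lambda_1t},
\end{equation}
where $u_\sigma$ acts only on $\theta$. Let $v=\partial_tU^t_bz$ and differentiate \eqref{Ut} in $t$. The Hamiltonian vector field differs from its image under $u_\sigma$ by $O(\sigma)$. Hence $D\phi_{-t}v=\dot\sigma\,\mathsf U+O(\sigma)$.

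Since $x(U^t_bz)$ does not depend on $t$, we have $v_u=0$. So if $v\neq0$, then $v$ and all its backward images lie outside $\mathcal C$. By Step 1,
\begin{equation}\label{cauchy}
|\partial_tU^t_bz|=|v'|\le e^{\omega_1t}\,|(D\phi_{-t}v)'|\le Ce^{-(\lambda_1-\omega_1)t}.
\end{equation}

\medskip\noindent\textbf{Step 4: limits.}
Fix $t$ and let $\Lambda\uparrow\LL$. The number $\sigma(t)$ solves $x\big(\phi_t((\phi_{-t}z)u_\sigma)\big)=x(z)+b$. The left side increases in $\sigma$, with slope bounded below, as long as the curve stays in $\cQ'$. By Lemma \ref{lem:flow}, the maps $U^t_b$ converge pointwise to a continuous local flow.

By the integrated form of \eqref{cauchy}, these flows converge uniformly as $t\to\infty$ to a continuous local flow $U_b$. Properties (i) and (ii) pass to both limits. So does (iii), written as $\int_\cQ\psi\circ U_b\,d\PP\le C\int\psi\,d\PP$ for bounded continuous $\psi\ge0$. \qed

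\section{Traces of saturated functions}\label{sec:traces}

We prove Proposition \ref{prop:trace}. Call a function \emph{regular} if it is bounded, Lipschitz and depends on finitely many coordinates. Regular functions are dense in all the $L^1$ spaces below.

\subsection{Unstable manifolds near a free past}

\begin{lemma}\label{lem:slab}
Let $y_0$ be a free past. There is $c_1>0$ with the following property. Suppose that $z\in\cN^-_\delta(y_0)$ and $\dist(\phi_{-t}z,\phi_{-t}z')\le c_1e^{-\lambda_1t}$ for all $t\ge0$. Then, uniformly as $\delta\to0$,
\[
y(z')-y(z)=o(\delta),\qquad \tau^-(z')-\tau^-(z)=o(1),\qquad \dist(\zeta,\zeta')=o(1).
\]
\end{lemma}

\begin{proof}
Write $\theta=\theta_0s_\sigma$ with $y(\theta_0)=y_0$ and $\sigma=O(\delta)$. Then $\theta a_{-\ell}=\theta_0a_{-\ell}s_{\sigma e^\ell}$. Take $\ell=\log(c/\delta)$, with $c$ a small constant, and put $t=\ell/\lambda$. Since $y_0$ is free, the orbit of $z$ stays at distance at least $\delta_0/2$ from $D$ during $[-t,0]$. If $c_1$ is small, the orbit of $z'$ also misses $D$ during this time. So both orbits are uncoupled on $[-t,0]$, and \eqref{lip} gives
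\[
\dist(\zeta,\zeta')\le c_1e^{(\omega-\lambda_1)t}=o(1).
\]
At time $-t$ we have $\theta'a_{-\ell}=\theta a_{-\ell}u_{\alpha_1}a_{\alpha_2}s_{\alpha_3}$ with $\alpha_i=O(e^{-\lambda_1t})=o(1)$. Therefore
\[
\theta'=\theta\,u_{\alpha_1e^\ell}\,a_{\alpha_2}\,s_{\alpha_3e^{-\ell}} .
\]
The first factor changes neither $y$ nor $\tau^-$. The second adds $\alpha_2$ to $\tau^-$ and preserves $y$. The third is $o(\delta)$-close to the identity.
\end{proof}

\subsection{Existence of the traces}

We construct $F^-_{y_0}$. The construction of $F^+_{x_0}$ is symmetric, and uniqueness is clear. Let $\Psi=\Phi\circ\phi_T$.

On each slice $\{y=\text{const}\}$ use the coordinates $(x,\tau^-,\zeta)$ and the measure $dn=dx\,d\tau^-\rho\,d\nu$. On $\cQ'$, the measure $\PP$ is comparable to $dy\,dn$. The map $S_b$ is continuous and sends slices to slices. Apply Proposition \ref{prop:man}(iii) to continuous functions which concentrate near a slice. This shows that, on \emph{every} slice, the image of $n$ under $S_b$ is at most $Cn$.

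Let $\Psi_y$ be the restriction of a Borel version of $\Psi$ to a slice. By Fubini's theorem we can choose $y_1$ close to $y_0$ such that, for almost every $y\in(-\delta_0,\delta_0)$, we have $\Psi_y=\Psi_{y_1}\circ S_{y_1-y}$ almost everywhere. Define $\Psi^*=\Psi_{y_1}\circ S_{y_1-y_0}$ on the slice $y_0$. By the flow property, for almost every such $y$,
\begin{equation}\label{slice}
\Psi_y=\Psi^*\circ S_{y_0-y}\qquad n\text{-a.e. on }\ \mathcal O=\{|x|<2\delta_0,\ -\tfrac92<\tau^-<-\tfrac12\}\times\cZ .
\end{equation}
As $y\to y_0$, the maps $S_{y_0-y}$ tend uniformly to the identity and distort $n$ by a bounded factor. Approximating $\Psi^*$ by regular functions, we obtain
\begin{equation}\label{L1}
\|\Psi^*\circ S_{y_0-y}-\Psi^*\|_{L^1(\mathcal O,n)}\to0 .
\end{equation}

It remains to show that $\Psi^*$ does not depend on $x$. Let $f(x,\tau^-,\zeta)$ be regular, with $\|f-\Psi^*\|_{L^1(\mathcal O,n)}<\eta$. By \eqref{slice} and \eqref{L1},
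\[
\limsup_{\delta\to0}\frac1\delta\int_{\mathcal O\times\{|y-y_0|<2\delta\}}|\Psi-f|\,d\PP\le C\eta .
\]
Fix a small $b_1>0$ and let $|b|\le b_1$. By Lemma \ref{lem:slab}, $U_b$ maps $\cN^-_\delta(y_0)$ into this domain of integration when $\delta$ is small. Using $\Psi\circ U_b=\Psi$ and Proposition \ref{prop:man}(iii), we get
\[
\limsup_{\delta\to0}\frac1\delta\int_{\cN^-_\delta(y_0)}|f\circ U_b-f|\,d\PP\le C\eta .
\]
By the same lemma, $f\circ U_b-f(x+b,\tau^-,\zeta)\to0$ uniformly on the slab. Letting $\eta\to0$, we find that $\Psi^*(x+b,\tau^-,\zeta)=\Psi^*(x,\tau^-,\zeta)$ almost everywhere on $\{|x|<\delta_0,\ -4<\tau^-<-1\}\times\cZ$. On this set we can thus write $\Psi^*=F^-_{y_0}\circ\pi^-$. Statement (i) follows from \eqref{slice} and \eqref{L1}.

\subsection{Matching of the traces}

The two slabs cross, after transport by the flow, in the set
\[
\cR_\delta=\{z\in\cN^-_\delta(y_0):\ \pi^-z\in\cW_1,\ |x(\phi_{2T}z)-x_0|<\delta\}.
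\]
By \eqref{mono}, $(x\circ\phi_{2T},\,y,\,\pi^-)$ are coordinates on $\cR_\delta$, and in them $\PP$ is comparable to $dx\,dy\,d\tau\,\rho\,d\nu$. So $\cR_\delta$ has measure of order $\delta^2$, and it is a negligible part of either slab. We show that both traces still approximate $\Psi$ on it.

Let $f^\pm$ be regular functions which are $\eta$-close to $F^+_{x_0}$ and $F^-_{y_0}$ in $L^1(\cW_{3/2},\rho\,d\tau\,d\nu)$. For $0\le b\le b_1$, put $\widetilde U_b=\phi_{-2T}\circ U_b\circ\phi_{2T}$. This map preserves $\Psi$, distorts $\PP$ by a bounded factor, and adds $b$ to $x\circ\phi_{2T}$. If $b_1$ and $\delta$ are small, Lemma \ref{lem:slab} gives
\[
\widetilde U_b\cR_\delta\subset \cN^-_{2\delta}(y_0)\cap\{|x\circ\phi_{2T}-x_0-b|<\delta\}=:\cR_{\delta,b},
\]
and shows that $\widetilde U_b$ changes $f^-\circ\pi^-$ by $o(1)$. Hence
\[
\int_{\cR_\delta}|\Psi-f^-\circ\pi^-|\,d\PP\le C\int_{\cR_{\delta,b}}|\Psi-f^-\circ\pi^-|\,d\PP+o(\delta^2).
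\]
Average this inequality over $b\in[0,b_1]$. A given point belongs to $\cR_{\delta,b}$ only for $b$ in an interval of length $2\delta$. Using (i), we conclude that
\[
\limsup_{\delta\to0}\frac1{\delta^2}\int_{\cR_\delta}|\Psi-f^-\circ\pi^-|\,d\PP
\le\limsup_{\delta\to0}\frac C\delta\int_{\cN^-_{2\delta}(y_0)}|\Psi-f^-\circ\pi^-|\,d\PP\le C\eta .
\]
The symmetric argument on $\phi_{2T}\cR_\delta$, with the maps $\phi_{2T}\circ S_b\circ\phi_{-2T}$, gives the same bound for $\Psi-f^+\circ\pi^+\circ\phi_{2T}$ on $\cR_\delta$.

On $\cR_\delta$, the point $\pi^+\phi_{2T}z$ is $O(\delta)$-close to $\cS_{x_0,y_0}\pi^-z$. Adding the two bounds, we obtain
\[
\int_{\cW_1}|f^--f^+\circ\cS_{x_0,y_0}|\,\rho\,d\tau\,d\nu\le C\eta .
\]
The scattering map changes $\rho$ by a bounded factor. So by Lemma \ref{lem:S} we may replace $f^\pm$ by the traces, at the cost of another $C\eta$. Letting $\eta\to0$ proves (ii).

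\subsection{From the trace to the whole phase space}

Assume that $F^+_0=c$ on $\cW_{1/2}$. By the outgoing version of \eqref{slice} and Proposition \ref{prop:man}(i), we have $\Phi\circ\phi_{-T}=c$ almost everywhere on $O\times\cZ$. Here $O$ is the projection to $M$ of $\{|x|,|y|<\delta_0/2,\ |\tau^+-\frac52|<\frac14\}$, which does not depend on $\mu$.

The matrices $u_b$ and $s_b$ generate $PSL_2(\R)$. So every $\theta\in M$ is joined to $O$ by finitely many short horocycle arcs. Center a chart at the start of each arc, and compose the corresponding maps $U_b$ or $S_b$. By Proposition \ref{prop:man}(i), there is a neighborhood $O_\theta$ of $\theta$ such that, for all small $\mu$, the composition sends $O_\theta\times\cZ$ into $O\times\cZ$. It preserves saturated functions, and preimages of null sets are null. Hence $\Phi\circ\phi_{-T}=c$ almost everywhere on $O_\theta\times\cZ$. Finitely many of the sets $O_\theta$ cover $M$, which proves (iii). \qed

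\section{The scattering map along grazing orbits}\label{sec:graze}

We prove Proposition \ref{prop:kick}. Put $F=F^+_0$ and fix a free past $y'<0$.

\subsection{Orbits which miss the disc}

If $x,y\le0$, the geodesic $\gamma_{x,y}$ lies in the closed left half of the upper half plane. So it misses $\widetilde D$, and $\cS_{x,y}$ is the shift by $\Delta(x,y)$. Let $x<0$ be a free future. Proposition \ref{prop:trace}(ii), applied to the pairs $(0,0)$, $(0,y')$ and $(x,0)$, gives
\[
F^-_0=F^-_{y'}=F^+_x=F\qquad\text{on }\cW_1 .
\]
Applied to the pair $(x,y')$, it gives $F(\tau,\zeta)=F(\tau+\Delta(x,y'),\zeta)$ on $\cW_{9/10}$. The shifts $\Delta(x,y')$ are non-zero and tend to $0$ with $x$. Thus $\partial_\tau F=0$ on $\cW_{9/10}$.

Now take free futures $x_n\downarrow0$. For large $n$ the geodesic $\gamma_{x_n,y'}$ still misses $\widetilde D$, so $F^+_{x_n}=F$ on $\cW_{4/5}$. Writing $\cS_n=\cS_{x_n,0}$, we conclude that $F\circ\cS_n=F$ on $\cW_{3/4}$. By Lemma \ref{lem:S}, for $k\in C^\infty_c(-\frac12,\frac12)$ and $\psi\in\cT$,
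\begin{equation}\label{weak}
\int_{\cW_{3/4}}F\,\big[(k\psi)\circ\cS_n-k\psi\big]\,d\tau\,d\nu=0 .
\end{equation}

\subsection{Orbits which cut the disc}

The geodesic $\gamma_{x_n,0}$ cuts $\widetilde D$ along a chord of length $\ell_n\to0$, which shrinks to the point $i$. Let $\kappa_n>0$ and $d_n$ be the integrals of $g$ and of $|\nabla g|$ over this chord. Since $g$ vanishes at the ends of the chord, $\kappa_n\le\ell_nd_n$. Since $g\ge0$ is smooth, $|\nabla g|^2\le Cg$. So the Cauchy--Schwarz inequality gives
\begin{equation}\label{glaeser}
d_n^2\le C\ell_n\kappa_n=o(\kappa_n).
\end{equation}
The deflection of the impurity may be of order $d_n$, which is much larger than the kick. Estimate \eqref{glaeser} will show that it does not affect the first order.

Fix $w=(\tau,\zeta)\in\cW_{3/4}$, and let $z(t)$, $|t|\le T$, be the orbit which defines $\cS_nw$. Let $\theta^0(t)$ be the point with $x=x_n$, $y=0$ and $\tau^-=\tau+\lambda t$, and set $e=\max_t\dist(\theta(t),\theta^0(t))$. Along $z(t)$, the functions $x$, $y$ and $\tau^--\lambda t$ have derivatives $O(|\mu|(g+|\nabla g|))$. Each of them agrees with its value on $\theta^0$ at one end of $[-T,T]$. Hence $e\le C|\mu|(d_n+e)$, and so $e\le Cd_n$. By Taylor's formula,
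\[
\int_{-T}^T|g(\theta(t))-g(\theta^0(t))|\,dt\le C(ed_n+e^2)=o(\kappa_n).
\]
It follows that
\begin{equation}\label{dirac}
\frac{\lambda}{\kappa_n}\,g(\theta(t))\,dt\quad\text{converges to the Dirac mass at}\quad t_*=-\tau/\lambda .
\end{equation}
Also, by Gronwall's inequality, $\zeta(t)\to\phi^0_t\zeta$ uniformly on $[-T,T]$.

\medskip\noindent\textbf{The $\tau$ component.}
The function $\mathsf b=\log(\theta_{11}^2+\theta_{12}^2)$ is invariant under right multiplication by rotations, so it depends only on the base point. It satisfies $\mathsf b=\tau^++O(y^2)$ and $\mathsf R\mathsf b=1+O(y^2)$, and it equals $\tau^-$ when $y=0$. The base point moves in the direction $\theta$ with speed $\partial_\rho H$. Therefore
\[
\dot{\mathsf b}=\big(\lambda+\mu\chi'(\rho)\,g\cos q_0\big)\big(1+O(e^2)\big).
\]
We integrate over $[-T,T]$ and use \eqref{glaeser} and \eqref{dirac}. This shows that $\cS_n$ changes $\tau$ by
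\[
\frac{\mu\kappa_n}{\lambda}\,\big(\chi'\cos q_0\big)(\phi^0_{t_*}\zeta)+o(\kappa_n).
\]

\medskip\noindent\textbf{The $\zeta$ component.}
Let $\widehat\rho=\rho+\mu G/\lambda$. The energy $\lambda\widehat\rho$ of the impurity changes only through $q_0$, so its derivative is $-\mu\chi g\,p_0\sin q_0$. The impurity adds the force $\mu\chi g\sin q_0$ to $\dot p_0$. Hence, with $\widehat\zeta(t)=(\widehat\rho(t),p(t),q(t))$,
\[
\frac d{dt}\,\psi\big(\phi^0_{-t}\widehat\zeta(t)\big)=\mu\,\chi(\rho)\,g\,\sin q_0\ \big[\widehat\partial_{p_0}(\psi\circ\phi^0_{-t})\big]\big(\widehat\zeta(t)\big).
\]
The point $\phi^0_{-t}\widehat\zeta(t)$ equals $\zeta$ at $t=-T$. At $t=T$ it is the $\zeta$ component of $\cS_nw$.

\medskip
Combining the two components, we find that $\frac{\lambda}{\mu\kappa_n}\big[(k\psi)\circ\cS_n-k\psi\big]$ converges pointwise to
\[
k'(\tau)\,\psi\cdot\big(\chi'\cos q_0\big)\circ\phi^0_{t_*}
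+k(\tau)\,\big[\chi\sin q_0\ \widehat\partial_{p_0}(\psi\circ\phi^0_{-t_*})\big]\circ\phi^0_{t_*}.
\]
By \eqref{lip} and the boundedness of the forces, the sequence is dominated by a polynomial in finitely many $|p_j|$. So \eqref{weak} yields $\int(k'\mathcal A+k\mathcal B)\,d\tau=0$, where
\[
\mathcal A(\tau)=\int F\psi\cdot\big(\chi'\cos q_0\big)\circ\phi^0_{t_*}\,d\nu,\qquad
\mathcal B(\tau)=\int F\cdot\big[\chi\sin q_0\ \widehat\partial_{p_0}(\psi\circ\phi^0_{-t_*})\big]\circ\phi^0_{t_*}\,d\nu .
\]
The function $\mathcal A$ is $C^1$ and $\mathcal B$ is continuous. As $k$ is arbitrary,
\[
0=\mathcal B(0)-\mathcal A'(0)=\int F\sin q_0\,\big(\chi\,\widehat\partial_{p_0}\psi-\lambda^{-1}p_0\chi'\psi\big)\,d\nu
=\int F\sin q_0\ \widehat\partial_{p_0}(\chi\psi)\,d\nu .
\]
Since $\chi>0$ on $J$, multiplication by $\chi$ is a bijection of $\cT$. This proves \eqref{kick}. \qed

\section{Propagation through the lattice}\label{sec:brackets}

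We prove Proposition \ref{prop:br}. Call a function of $(p,q)$ \emph{local} if it depends on finitely many sites, is smooth, and is polynomial in $p$. A \emph{local vector field} $Y$ is a finite combination of the $\partial_{p_j},\partial_{q_j}$ with local coefficients. Its energy preserving lift to $\cZ$ is
\[
\widehat Y=Y-\lambda^{-1}(YH_\LL)\,\partial_\rho .
\]
The adjoint $\widehat Y^*$ with respect to $\nu$ maps $\cT$ to itself. So does the generator $L$ of $\phi^0_t$, which is antisymmetric. The lift respects brackets. Moreover $[Y,L]$ is local and, by conservation of energy, its lift is $[\widehat Y,L]$.

For $k\in C^\infty_c(-t_0,t_0)$, put $F_k=\int k(t)\,F\circ\phi^0_t\,dt$. Let $\ga$ be the space of local vector fields $Y$ such that
\[
\int F_k\,\widehat Y^*\psi\,d\nu=0\qquad\text{for all $k$ and all }\psi\in\cT .
\]

\begin{lemma}\label{lem:alg}
The space $\ga$ is closed under brackets, under multiplication by local functions, and under $Y\mapsto[Y,L]$. If $c(q)$ is local and non-zero almost everywhere, and $c\,\partial_{p_j}\in\ga$, then $\partial_{p_j}\in\ga$.
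\end{lemma}

\begin{proof}
The first two properties hold because $\cT$ is invariant under the adjoints and under multiplication by local functions. The third follows in the same way from the identity $\int F_k\,L\psi\,d\nu=\int F_{k'}\,\psi\,d\nu$. For the last one, put $c_n=c^2/(c^2+1/n)$. Then $c_n\partial_{p_j}\in\ga$, and the adjoint of its lift is $-c_n\widehat\partial_{p_j}$. Let $n\to\infty$ and use dominated convergence.
\end{proof}

\begin{lemma}
The space $\ga$ contains $\partial_{p_j}$ and $\partial_{q_j}$ for all $j\in\LL$.
\end{lemma}

\begin{proof}
By \eqref{kick} and Lemma \ref{lem:alg}, $\partial_{p_0}\in\ga$. Suppose that $\partial_{p_j}\in\ga$. Then $\partial_{q_j}=[\partial_{p_j},L]\in\ga$. Since $\LL$ is connected, it is enough to show that $\partial_{p_l}\in\ga$ for every neighbor $l$ of $j$.

For a real analytic function $f$ on $\T$, put
\[
Y_f=\sum_{l\sim j}f(q_l-q_j)\,\partial_{p_l},
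\]
and let $\mathcal F$ be the space of those $f$ with $Y_f\in\ga$. The bracket $[\partial_{q_j},L]$ equals $\eps Y_{W''}$ plus a local multiple of $\partial_{p_j}$. So $W''\in\mathcal F$. A direct computation gives
\[
[Y_f,L]=\sum_{l\sim j}\Big(f(q_l-q_j)\,\partial_{q_l}-f'(q_l-q_j)(p_l-p_j)\,\partial_{p_l}\Big),
\]
\[
[Y_f,[Y_f,L]]=-Y_{(f^2)'},\qquad [\partial_{q_j},Y_f]=-Y_{f'} .
\]
Hence $\mathcal F$ is closed under $f\mapsto f'$ and $f\mapsto(f^2)'$.

This forces $\mathcal F$ to be infinite dimensional. Otherwise, being closed under differentiation, it would consist of trigonometric polynomials of bounded degree. But $W''$ is not constant, and $f\mapsto(f^2)'$ doubles the degree.

Choose linearly independent $f_i\in\mathcal F$, as many as $j$ has neighbors. The function $c(q)=\det\big(f_i(q_l-q_j)\big)_{i,l}$ is analytic and not identically zero, so it is non-zero almost everywhere. By Cramer's rule $c\,\partial_{p_l}\in\ga$, and Lemma \ref{lem:alg} gives $\partial_{p_l}\in\ga$.
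\end{proof}

Letting $k$ tend to a Dirac mass, we get $\widehat YF=0$ in the weak sense for every local vector field $Y$.

The fields $p_l\partial_{p_j}-p_j\partial_{p_l}$ are their own lifts, and their flows preserve $\nu$ and $\cT$. So $F$ is invariant under all rotations of finitely many momenta, and in particular under their even permutations. The momenta are independent and identically distributed, and independent of $(\rho,q)$. The proof of the Hewitt--Savage law only needs to exchange two disjoint blocks of variables, which may be taken of even size. It shows that $F=F(\rho,q)$.

The equation $\widehat\partial_{p_0}F=0$ now reads $p_0\,\partial_\rho F=0$. Since $J$ is an interval, $F=F(q)$. Finally, $\partial_{q_j}F=0$ for all $j$, and the conditional law of any finite set of angles has a smooth positive density. So $F$ is measurable with respect to the tail $\sigma$-algebra of $\gm$. As $\gm$ is extremal, $F$ is constant. \qed

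\appendix
\section{Existence of admissible discs}\label{app}

Fix a closed geodesic $c_0$ of $\Sigma$. The set $\Xi$ of endpoints of its lifts is countable, $\Gamma$-invariant and dense in the boundary of the hyperbolic plane. Let $\mathcal G$ be the countable family of geodesics with both endpoints in $\Xi$. The projection of each of them is asymptotic to $c_0$ at both ends.

Choose $\tilde c\in\mathcal G$ which is not a lift of $c_0$, and a point $\tilde o\in\tilde c$ which lies on no other member of $\mathcal G$. Two axes of $\Gamma$ with a common endpoint coincide, so the stabilizer of $\tilde c$ is trivial. Hence the projected geodesic $c$ passes exactly once through the projected point $o$, say at time $0$. A member of $\mathcal G$ which is not a translate of $\tilde c$ projects to a curve that misses $o$. In particular $o\notin c_0$. Choose the chart in which $\tilde c$ is the imaginary axis and $\tilde o=i$.

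Since $\infty\in\Xi$, the group $\Gamma$ contains a map $\mathsf h(z)=\alpha+\Theta(z-\alpha)$, with $\Theta>1$ and $\alpha\in\Xi$, whose axis is a lift of $c_0$. The translates of $\tilde c$ which end at $\alpha$ form at most two orbits of the cyclic stabilizer of $\alpha$. So we can choose $\alpha_-<\alpha<\alpha_+$ in $\Xi$ such that the geodesics $\tilde c_\pm$ from $\alpha$ to $\alpha_\pm$ are not translates of $\tilde c$. The compact set
\[
\mathcal K=c([1/2,\infty))\cup c_0\cup c_+\cup c_-\subset\Sigma
\]
does not contain $o$.

The numbers $x^\pm_n=1/\mathsf h^n(\alpha_\pm)$ tend to $0$ from the two sides. The geodesic $\gamma_{x_n^\pm,0}$ converges to $\tilde c$. Its image under $\mathsf h^{-n}$ converges to $\tilde c_\pm$ and has the same forward endpoint. By convexity of the distance to a geodesic, the part in between stays close to the axis of $\mathsf h$. So for large $n$ the ray $\{\tau^+\ge1/2\}$ of $\gamma_{x_n^\pm,0}$ projects into any given neighborhood of $\mathcal K$. These rays, and that of $\gamma_{0,0}$, therefore stay at a fixed distance $d>0$ from $o$. The same construction at the endpoint $0$ gives numbers $y_n^\pm\to0$ with the analogous property for the rays $\{\tau^-\le-1/2\}$, after decreasing $d$.

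A point with $|y|\le2\delta_0$ and $\tau^+\ge1/2$ is joined to the point with the same $(x,\tau^+)$ and $y=0$ by a stable horocycle arc of length $O(\delta_0)$. The same holds in the past. Also, $\tilde c$ contains no lift of $o$ other than $\tilde o$. Hence, for small $\delta_0$, every sufficiently small disc tangent to $c$ at $o$ on the right satisfies Definition \ref{def:adm}. \qed

\end{document}
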